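# Finiteness properties of non-uniform lattices: depth in place of dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gandini proved that a non-uniform lattice on an $n$-dimensional locally finite CAT(0) complex is not of type $FP_n$. We show that finiteness already fails, even over $\mathbb Q$, in the first degree where compactly supported cohomology survives in reduced $\ell^2$-cohomology. For sufficiently thick buildings this replaces the dimension by the least $k$ with $H^k(W;\mathbb QW)\neq0$, where $W$ is the Weyl group. The new bound is attained for every infinite right-angled $W$. In particular, some right-angled hyperbolic buildings admit finitely generated non-uniform lattices, contrary to a conjecture of Farb, Hruska and Thomas. Finally, we show that the torsion criterion behind Gandini's theorem is false over $\mathbb Q$.

## 1. Introduction

Let $\phi(\Gamma)$ be the supremum of those $k$ for which $\Gamma$ is of type $FP_k$ over $\mathbb Z$. Define $\phi_{\mathbb Q}(\Gamma)$ likewise over $\mathbb Q$. Then $\phi\le\phi_{\mathbb Q}$.

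### Known results

Gandini [G1] proved that $\phi(\Gamma)<n$ for every non-uniform lattice $\Gamma$ on a locally finite CAT(0) polyhedral complex of dimension $n$. He extended this to contractible complexes in [G2]. The reason is that $\Gamma$ has arbitrarily large finite subgroups. By a theorem of P. Kropholler [K1], refined by Leary and Nucinkis [LN], this gives
$$\phi(\Gamma)<\operatorname{cd}_{\mathbb Q}\Gamma\le n. \tag{1}$$
To my knowledge, (1) is still the best general bound.

More is known for special lattices.

- Non-uniform $S$-arithmetic groups over function fields have $\phi=n-1$, by Bux–Wortman [BW] and Bux–Köhl–Witzel [BKW].
- Marchionna [M] has recently proved new lower bounds for twin building lattices. She also surveys the negative results of Abramenko and Abramenko–Gates for special diagrams. The general upper bound recorded there is still governed by the dimension.
- Farb, Hruska and Thomas conjectured that no non-uniform lattice on a right-angled hyperbolic building is finitely generated [FHT, Conjecture 34]. Thomas and Wortman [TW] proved this for lattices with a strict fundamental domain.

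### New results

Let $G$ be a locally compact group. A *$G$-complex* is a locally finite CW complex $X$ whose cells are permuted by $G$, with each cell stabiliser compact, open, and fixing its cell pointwise. We orient the cells $G$-invariantly. After barycentric subdivision, Gandini's setting is the case $G=\operatorname{Aut}(X)$.

The *$\ell^2$-depth* $\delta(X)$ is the least $k$ for which there are

- a square-summable real $k$-cycle $z$, supported on finitely many $G$-orbits of cells, and
- a finitely supported real $k$-cocycle $u$ with $\langle u,z\rangle\neq0$.

Put $\delta(X)=\infty$ if there is no such $k$. When $G$ acts cocompactly, $\delta(X)$ is the first degree in which the map from $H^*_c(X;\mathbb R)$ to reduced $\ell^2$-cohomology is non-zero.

**Theorem A.** *Let $X$ be a $\mathbb Q$-acyclic $G$-complex and $\Gamma$ a non-uniform lattice in $G$. If $\delta(X)$ is finite, then $\phi_{\mathbb Q}(\Gamma)<\delta(X)$. In particular, under the hypotheses of Gandini's theorem,*
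$$\phi(\Gamma)<\min\{n,\delta(X)\}.$$

For buildings this gives an explicit bound. Let $(W,S)$ be a Coxeter system with $S$ finite and $W$ infinite. A subset $T\subseteq S$, possibly empty, is *spherical* if the subgroup $W_T$ it generates is finite. The non-empty spherical subsets form a simplicial complex $L$, the *nerve*. Write $L_J$ for its full subcomplex on $J\subseteq S$, and put
$$d(W)=\min\{k:\ \widetilde H_{k-1}(L_{S\setminus T};\mathbb Q)\ne0\text{ for some spherical }T\}.$$
By [D, Theorem 8.5.1], $d(W)$ is the *lowest* degree in which $H^*(W;\mathbb QW)\neq0$, whereas $\operatorname{cd}_{\mathbb Q}W$ is the highest.

Consider a building of type $(W,S)$ in which each $s$-panel has $N_s<\infty$ chambers. For a reduced word $w=s_1\cdots s_l$, put $n_w=\prod_i(N_{s_i}-1)$. This is the number of chambers at Weyl distance $w$ from a given one. Call the building *sufficiently thick* if
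$$\sum_{w\in W}1/n_w<\infty .$$
This holds if $N_s>|S|$ for all $s$, since at most $|S|(|S|-1)^{l-1}$ elements have length $l\geq1$. It also holds for all thick Euclidean buildings.

**Theorem B.** *Let $G$ be a closed group of automorphisms of a sufficiently thick building of type $(W,S)$, with finitely many orbits of chambers. Every non-uniform lattice $\Gamma<G$ satisfies*
$$\phi(\Gamma)\le\phi_{\mathbb Q}(\Gamma)<d(W).$$

The bound on $\phi_{\mathbb Q}$ is optimal for every right-angled type.

**Theorem C.** *Let $(W,S)$ be right-angled and infinite. Let $m$ be the number of non-commuting pairs $\{s,t\}\subseteq S$, and $m_s$ the number of them containing $s$. Let $q$ be a prime power with $q+1\ge m$, and let $N_s>|S|$ be a multiple of $(q+1)^{m_s}$. Then the automorphism group of the right-angled building with panel sizes $N_s$ contains a non-uniform lattice $\Gamma$ with*
$$\phi_{\mathbb Q}(\Gamma)=d(W)-1 .$$
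*If $L_{S\setminus T}$ is $(k-1)$-connected for every spherical $T$, then $\Gamma$ is of type $F_k$.*

Here are three consequences.

1. **The gain over (1) is unbounded.** Let $W$ be right-angled, with $L$ a flag triangulation of the $(n-1)$-torus, $n\ge2$. Every $L_{S\setminus T}$ is connected and $H_1(L;\mathbb Q)\ne0$, so $d(W)=2$. The lattices in Theorem B have $\operatorname{cd}_{\mathbb Q}\Gamma=n$ (Remark 4), so (1) gives only $\phi\le n-1$. Theorem B gives $\phi\le1$, and by Theorem C this value occurs.

2. **Conjecture 34 of [FHT] is false.** For the right-angled pentagon, take $m=5$, $m_s=2$ and $q=4$. Then Bourdon's building $I_{5,25}$ has a finitely generated non-uniform lattice. More generally, every compact right-angled polytope in $\mathbb H^n$, $n\geq2$, is the chamber of a building with a non-uniform lattice of type $F_{n-1}$ that is not of type $FP_n$ over $\mathbb Q$. Indeed, $L$ is then an $(n-1)$-sphere and the other $L_{S\setminus T}$ are contractible.

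3. **Kac–Moody groups.** Let $\Lambda$ be a Kac–Moody group over $\mathbb F_q$ with infinite Weyl group $W$ and $q>|S|$. Modulo its finite centre, it is a non-uniform lattice on a building of type $W\times W$ [R]. The Künneth formula gives $d(W\times W)=2d(W)$. Hence $\phi_{\mathbb Q}(\Lambda)<2d(W)$.

Leary and Nucinkis [LN] suggested that a hypothesis weaker than theirs might still bound torsion. Type $FP$ over $\mathbb Q$ does not, so the argument for (1) cannot be run with rational coefficients.

**Theorem D.** *There is a group of type $FP$ over $\mathbb Q$, of rational cohomological dimension at most $2$, that contains $(\mathbb Z/2)^r$ for every $r$.*

Theorem A adds nothing to (1) when $\delta(X)=\infty$. I do not know whether the thickness hypothesis in Theorem B can be removed.

## 2. Proof of Theorem A

For a $\Gamma$-set $\Omega$ with finite stabilisers, put
$$\operatorname{vol}\Omega=\sum_{\sigma\in\Gamma\backslash\Omega}|\Gamma_\sigma|^{-1}.$$
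Let $\sigma$ be a cell of a $G$-complex. A discrete subgroup $\Gamma<G$ is a lattice if and only if $\operatorname{vol}(G\sigma)<\infty$. It is uniform if and only if $\Gamma\backslash G\sigma$ is finite [BL, Chapter 1].

Call a set *$\Gamma$-finite* if it lies in finitely many $\Gamma$-orbits. Chains are allowed to be infinite. Their boundaries are defined because $X$ is locally finite.

**Lemma 1.** *Let $X$ be a $\mathbb Q$-acyclic $G$-complex, and let $\Gamma<G$ be discrete and of type $FP_k$ over $\mathbb Q$. There is a $\Gamma$-invariant, $\Gamma$-finite set $\Omega_0$ of $k$-cells with the following property. If $u$ is a finitely supported $k$-cocycle vanishing on $\Omega_0$, then $\langle u,z\rangle=0$ for every real $k$-cycle $z$ with $\Gamma$-finite support.*

*Proof.* Cell stabilisers in $\Gamma$ are finite, so the ordinary cellular chain complex $C_*=C_*(X;\mathbb Q)$ is a projective resolution of $\mathbb Q$ over $\mathbb Q\Gamma$. Choose a projective resolution $P_*$ with $P_k$ finitely generated. The comparison theorem gives an equivariant chain map $f:C_*\to P_*\to C_*$ and an equivariant homotopy $h$ with
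$$1-f=\partial h+h\partial .$$
The image $f(C_k)$ lies in a finitely generated submodule. It is therefore supported on a finite union $\Omega_0$ of $\Gamma$-orbits.

Every equivariant linear map $a:C_i\to C_j$ extends to real chains with $\Gamma$-finite support, by $a(\sum z_\sigma\sigma)=\sum z_\sigma a(\sigma)$. Indeed, for fixed cells $\sigma$ and $\tau$, only finitely many $\gamma\in\Gamma$ satisfy $\tau\in\gamma\operatorname{supp}a(\sigma)$. Thus each coefficient is a finite sum. The result again has $\Gamma$-finite support, and extension respects sums and compositions.

A cycle $z$ with $\Gamma$-finite support therefore satisfies
$$z=fz+\partial hz. \tag{2}$$
The cocycle $u$ vanishes on $fz$, which is supported on $\Omega_0$. Being a finitely supported cocycle, it also vanishes on $\partial hz$. ∎

The next lemma is where finite covolume enters. Its proof uses the standard von Neumann trace.

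**Lemma 2.** *Let $\Omega$ be a $\Gamma$-set with finite stabilisers and $\operatorname{vol}\Omega<\infty$. In every closed $\Gamma$-invariant subspace $Z\subseteq\ell^2(\Omega)$, the vectors with $\Gamma$-finite support are dense.*

*Proof.* For a bounded equivariant operator $A$ on $\ell^2(\Omega)$, put
$$\operatorname{tr}A=\sum_{\sigma\in\Gamma\backslash\Omega}\frac{\langle A\sigma,\sigma\rangle}{|\Gamma_\sigma|}.$$
For every bounded equivariant $U$ we have
$$\operatorname{tr}(U^*U)=\sum_{(\sigma,\tau)\in\Gamma\backslash(\Omega\times\Omega)}\frac{|\langle U\sigma,\tau\rangle|^2}{|\Gamma_\sigma\cap\Gamma_\tau|}=\operatorname{tr}(UU^*).$$

Let $V$ be the orthogonal complement in $Z$ of those vectors of $Z$ that have $\Gamma$-finite support. Let $p$ be the orthogonal projection onto $V$.

Given $\varepsilon>0$, choose a finite union of orbits $\Omega'$ with $\operatorname{vol}(\Omega\setminus\Omega')<\varepsilon$. The projection $p'$ onto $\ell^2(\Omega\setminus\Omega')$ is injective on $V$. So the partial isometry $U$ in the polar decomposition of $p'p$ is equivariant and satisfies $U^*U=p$ and $UU^*\le p'$. Hence
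$$\operatorname{tr}p\le\operatorname{tr}p'<\varepsilon .$$
Thus $\|p\sigma\|^2=\langle p\sigma,\sigma\rangle=0$ for every $\sigma$, and $V=0$. ∎

*Proof of Theorem A.* Let $k=\delta(X)$, with witnesses $z$ and $u$. Suppose that $\Gamma$ is of type $FP_k$ over $\mathbb Q$, and take $\Omega_0$ from Lemma 1.

The set of $g\in G$ for which $g\operatorname{supp}u$ meets $\Omega_0$ is a finite union of sets $\Gamma\cdot\{g:g\tau=\sigma\}$. Each set in braces is compact or empty. Since $\Gamma\backslash G$ is not compact, there is $g\in G$ such that $gu$ vanishes on $\Omega_0$.

Let $\Omega$ be a finite union of $G$-orbits supporting $z$. Then $\operatorname{vol}\Omega<\infty$. The space $Z$ of cycles in $\ell^2(\Omega)$ is $G$-invariant. It is closed, because each of its defining equations involves finitely many coordinates.

By Lemma 1, $gu$ vanishes on the vectors of $Z$ with $\Gamma$-finite support. By Lemma 2, it vanishes on all of $Z$. But $gz\in Z$ and $\langle gu,gz\rangle=\langle u,z\rangle\ne0$, a contradiction.

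The last assertion of the theorem follows by combining this with (1). ∎

## 3. Proof of Theorem B

Let $K$ be the order complex of the poset of spherical subsets of $S$. It is a cone with apex $\varnothing$. For a simplex $\tau$ of $K$, let $S(\tau)$ be the smallest member of the chain $\tau$.

For $J\subseteq S$, let $K^J$ be the subcomplex of those $\tau$ with $S(\tau)\cap J\ne\varnothing$. The poset map $U\mapsto U\cap J$ shows that $K^J\simeq L_J$. Hence
$$H_k(K,K^J)\cong\widetilde H_{k-1}(L_J). \tag{3}$$

The *Davis realisation* of a chamber system over $S$ has one simplex $(\tau,R)$ for each simplex $\tau$ of $K$ and each residue $R$ of type $S(\tau)$. Each chamber $c$ determines a copy $K_c$ of $K$, consisting of the simplices $(\tau,R)$ with $c\in R$. These copies cover the realisation. The Davis realisation of a building is CAT(0), hence contractible [D, Chapter 18].

Cycles of the following kind are familiar from the $\ell^2$-cohomology of buildings [DJ, DDJO]. We give a direct construction.

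**Proposition 3.** *Let $X$ be the Davis realisation of a building with panel sizes $N_s$. Let $T$ be spherical and $J=S\setminus T$. Suppose that $\widetilde H_{k-1}(L_J;\mathbb Q)\ne0$ and $\sum_{w\in W_J}1/n_w<\infty$. Then $X$ has a square-summable $k$-cycle pairing non-trivially with a finitely supported cocycle.*

*Proof.* Fix a chamber $c_0$. For a chamber $c$ at Weyl distance $w$ from $c_0$, put
$$\psi(c)=\begin{cases}(-1)^{\ell(w)}/n_w,&w\in W_J,\\0,&w\notin W_J.\end{cases}$$
Then $\sum_c\psi(c)^2=\sum_{w\in W_J}1/n_w<\infty$.

Every $s$-panel consists of one chamber at some Weyl distance $w$ from $c_0$ and $N_s-1$ chambers at distance $ws$, where $\ell(ws)=\ell(w)+1$. So $\psi$ sums to zero on each $s$-panel with $s\in J$.

By (3), there are a $k$-chain $\alpha$ of $K$ with boundary in $K^J$, and a $k$-cocycle $\kappa$ of $K$ vanishing on $K^J$, such that $\langle\kappa,\alpha\rangle\ne0$. Let $\alpha_c$ be the copy of $\alpha$ in $K_c$, and put
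$$z=\sum_c\psi(c)\,\alpha_c .$$

The coefficient of $(\tau,R)$ in $z$ is $\alpha(\tau)\sum_{c\in R}\psi(c)$. Spherical residues have bounded size, so $z$ is square-summable.

The coefficient of $(\tau,R)$ in $\partial z$ is $(\partial\alpha)(\tau)\sum_{c\in R}\psi(c)$. If the first factor is non-zero, then $R$ is a disjoint union of $s$-panels for some $s\in J$, so the second factor vanishes. Thus $z$ is a cycle.

Let $R_0$ be the $T$-residue of $c_0$, which is finite. Put $u(\tau,R)=\kappa(\tau)$ if $R\subseteq R_0$, and $u(\tau,R)=0$ otherwise. If $\kappa(\tau)\ne0$, then $S(\tau)\subseteq T$. It follows that $u$ restricts on $K_c$ to $\kappa$ when $c\in R_0$, and to $0$ when $c\notin R_0$. So $u$ is a finitely supported cocycle.

Finally, $W_T\cap W_J=1$ gives
$$\langle u,z\rangle=\langle\kappa,\alpha\rangle\sum_{c\in R_0}\psi(c)=\langle\kappa,\alpha\rangle\ne0 .\qquad∎$$

*Proof of Theorem B.* Passing to subgroups of finite index, we may assume that $G$ preserves types. Then $X$ is a contractible cocompact $G$-complex. Proposition 3 gives $\delta(X)\le d(W)$, and Theorem A applies. ∎

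**Remark 4.** In Theorem B, suppose that $\dim L=n-1$ and $\widetilde H_{n-1}(L;\mathbb Q)\ne0$. Then $\operatorname{cd}_{\mathbb Q}\Gamma=n$. Indeed, $\dim X=n$, and Proposition 3 and Lemma 2 give a non-zero $n$-cycle $z$ with $\Gamma$-finite support. If $\operatorname{cd}_{\mathbb Q}\Gamma<n$, we could take $P_n=0$ in the proof of Lemma 1. Then (2) would give $z=0$.

## 4. Proof of Theorem C

We lift an arithmetic lattice from a product of trees, using one tree for each non-commuting pair of generators. Thomas [T] earlier extended lattices on a single tree to right-angled buildings. The connectivity argument is in the spirit of [BB] and [JNW].

### 4.1. The arithmetic lattice

Let $E$ be the set of non-commuting pairs in $S$. Since $1\le m\le q+1$, we may identify $E$ with a set of rational points of the projective line over $\mathbb F_q$. Let $\mathcal O_E$ be the ring of rational functions regular outside $E$, and put
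$$\Lambda=\mathrm{SL}_2(\mathcal O_E)/\{\pm1\}.$$
For $e\in E$, the group $\Lambda$ acts faithfully on the $(q+1)$-regular Bruhat–Tits tree $\mathcal T_e$, preserving its bipartition.

The next lemma is classical reduction theory, as in Serre [Se, Chapter II] and Stuhler [St].

**Lemma 5.** *There is a family of integer-valued functions $b_\xi(x)=\sum_eb_{\xi,e}(x_e)$ on the vertices $x=(x_e)$ of $\prod_e\mathcal T_e$ with the following properties.*

1. *From each vertex of $\mathcal T_e$, the function $b_{\xi,e}$ rises by $1$ along one edge and falls by $1$ along the other $q$.*
2. *$b_\xi+b_\eta\le0$ whenever $\xi\ne\eta$.*
3. *The function $\nu=\max_\xi b_\xi$ is non-negative, unbounded and $\Lambda$-invariant. The number of $\Lambda$-orbits in $\nu^{-1}(r)$ is bounded independently of $r$.*
4. *The stabiliser $\Lambda_x$ is finite, of order at least $q^{\nu(x)}$.*

*Proof.* Represent each $x_e$ by a lattice over the local ring at $e$. Together with $\mathcal O_E^2$, these lattices define a rank two vector bundle $V$ on the projective line. It is determined by $x$ up to twisting by a divisor supported on $E$. For a line $\xi$ in the generic fibre, put
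$$b_\xi(x)=2\deg(V\cap\xi)-\deg V .$$
This is unchanged by twisting.

The neighbours of $x_e$ are represented by the sublattices of index $q$. These correspond to the lines in the fibre of $V$ at $e$. Passing to such a sublattice lowers $\deg V$ by one. It preserves $\deg(V\cap\xi)$ if the chosen line is the fibre of $V\cap\xi$, and lowers that degree by one otherwise. The distinguished neighbour depends only on $x_e$ and $\xi$. This proves the sum decomposition and property 1.

Property 2 follows from the injection $(V\cap\xi)\oplus(V\cap\eta)\to V$.

By Grothendieck's splitting theorem, $V\cong\mathcal O(a)\oplus\mathcal O(a')$ with $a\ge a'$. Thus $\nu(x)=a-a'$, which is unbounded by property 1. Two vertices with the same value of $\nu$ have isomorphic bundles after twisting, so they lie in one $\mathrm{GL}_2(\mathcal O_E)$-orbit. Scalars act trivially. The subgroup $\mathcal O_E^\times\,\mathrm{SL}_2(\mathcal O_E)$ has finite index in $\mathrm{GL}_2(\mathcal O_E)$, because $\mathcal O_E^\times$ is finitely generated. This proves property 3.

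The stabiliser of $x$ in $\mathrm{SL}_2(\mathcal O_E)$ is the finite group of determinant one automorphisms of $V$. It contains the unipotent group $\operatorname{Hom}(\mathcal O(a'),\mathcal O(a))$, which has order $q^{\nu(x)+1}$ and injects into $\Lambda$. This proves property 4. ∎

### 4.2. Lifting to the building

For $e=\{s,t\}$, call the two vertex types of $\mathcal T_e$ type $s$ and type $t$. Let $F_s$ be a cyclic group of order $N_s/(q+1)^{m_s}$, and put
$$\mathcal C=\prod_{e\in E}\operatorname{Edges}(\mathcal T_e)\times\prod_{s\in S}F_s .$$
We make $\mathcal C$ a chamber system over $S$. The $s$-panel of $c$ is obtained by letting the following coordinates vary independently:

- the coordinate in $F_s$, freely;
- for each $e\ni s$, the edge $c_e$, among the edges at its endpoint of type $s$.

This panel has $N_s$ elements. Distinct commuting generators move disjoint sets of coordinates. Let $Y$ be the Davis realisation of $\mathcal C$.

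Identify $\mathcal T_e$ with the Bass–Serre tree of $Z_{e,s}*Z_{e,t}$, where both factors are cyclic of order $q+1$. This identifies $\mathcal C$ with the group
$$\Pi'=\prod_{e=\{s,t\}}(Z_{e,s}*Z_{e,t})\times\prod_sF_s .$$
The $s$-panels become the left cosets of $A_s=F_s\times\prod_{e\ni s}Z_{e,s}$.

Let $\Pi$ be the free product of the groups $A_s$, modulo the relations $[A_s,A_t]=1$ for distinct commuting $s,t$. With the cosets of the $A_s$ as panels, $\Pi$ is the right-angled building with panel sizes $N_s$ [D, Example 18.1.10]. Let $X$ be its Davis realisation.

Point stabilisers of $\Pi$ on $X$ are conjugates of the groups $\prod_{s\in U}A_s$ with $U$ spherical. The natural surjection $\Pi\to\Pi'$ is injective on these groups. Its kernel therefore acts freely on $X$, with quotient $Y$. Thus $X$ is the universal cover of $Y$.

The group $\Lambda$ acts on $\mathcal C$ through the tree coordinates, taking $s$-panels to $s$-panels. So it acts on $Y$. **Let $\Gamma$ be the group of all lifts to $X$ of elements of $\Lambda$.** It acts on the building by type-preserving automorphisms. Its chamber orbits correspond bijectively to the $\Lambda$-orbits in $\mathcal C$, with isomorphic stabilisers.

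Extend $b_{\xi,e}$ to edges by taking the larger of the two endpoint values. For $c\in\mathcal C$, put
$$b_\xi(c)=\sum_eb_{\xi,e}(c_e),\qquad H(c)=\max_\xi b_\xi(c).$$
Thus $H(c)$ is the maximum of $\nu$ on the vertices of the cube $\prod_e c_e$.

Each vertex lies in the cubes of boundedly many chambers. By Lemma 5, the chambers with $H=r$ therefore form boundedly many orbits. Their stabilisers are finite, of order at least a fixed positive multiple of $q^r$. Moreover, $H$ is unbounded. So $\Gamma$ has finite covolume and infinitely many chamber orbits. The automorphism group of the building is chamber-transitive, so $\Gamma$ is a non-uniform lattice in it.

### 4.3. Ordering the chambers

Choose an injection $\iota$ of each coordinate set of $\mathcal C$ into $\mathbb N$, and let $\iota(c)$ be the sum over the coordinates of $c$. Order $\mathcal C$ lexicographically by $(H,\iota)$, breaking ties arbitrarily. Each set of ties is finite, so this is a well-ordering. It need not be $\Lambda$-invariant.

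Call $c$ *high* if $H(c)>2m$. For such $c$, put
$$T(c)=\{s\in S: c\text{ is the first chamber of its }s\text{-panel}\}.$$

**Lemma 6.** *Let $c$ be high. Then $T(c)$ is spherical. For spherical $U$, the chamber $c$ is first in its $U$-residue if and only if $U\subseteq T(c)$.*

*Proof.* Choose $\xi$ with $H(c)=b_\xi(c)$. We first show that $H=b_\xi$ on every spherical residue containing $c$.

Each $b_\eta$ varies by $m$ on a cube. So property 2 of Lemma 5 gives $b_\xi(c')+b_\eta(c')\le m$ for every chamber $c'$ and every $\eta\ne\xi$. If $c'$ lies in a spherical residue with $c$, then each $c'_e$ shares a vertex with $c_e$. Hence $b_\xi(c')\ge b_\xi(c)-m>m$, and so $b_\eta(c')<0$. Thus $H(c')=b_\xi(c')$.

Now let $e=\{s,t\}\in E$. Consider the endpoint of $c_e$ at which $b_{\xi,e}$ is smaller, and say it has type $s$. The other edges at this endpoint have smaller $b_{\xi,e}$ than $c_e$ does. So $s\notin T(c)$. Thus $T(c)$ contains no non-commuting pair and is spherical.

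The $U$-residue of $c$ is a product of subsets of the coordinate sets. On it, $(H,\iota)$ is a sum of injective functions of the separate coordinates, namely $(b_{\xi,e},\iota)$ and $(0,\iota)$. Therefore $c$ is first in the residue exactly when it minimises each of these functions. The same holds for panels. The coordinates that move in the residue are those that move in the $s$-panels of $c$ for $s\in U$, and they range over the same sets. This proves the last assertion. ∎

### 4.4. Conclusion

Let $Y_0$ be the union of the $K_c$ with $c$ not high, and let $X_0$ be its preimage in $X$. Then $\Gamma$ acts cocompactly on $X_0$, with finite stabilisers.

Add the remaining $K_c$ to $Y_0$ in order. A simplex $(\tau,R)$ of $K_c$ is already present exactly when $c$ is not first in $R$. By Lemma 6, this means that $S(\tau)\not\subseteq T(c)$. Hence $K_c$ is attached along $K^{S\setminus T(c)}$.

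The preimage of $K_c$ in $X$ is a disjoint union of copies of $K$. So $X$ is obtained from $X_0$ by a well-ordered sequence of attachments of copies of $K$ along subcomplexes $K^{S\setminus T}$, with $T$ spherical.

Put $d=d(W)$. By (3), every pair $(K,K^{S\setminus T})$ has zero rational homology in degrees at most $d-1$. Excision and transfinite induction give the same for $(X,X_0)$. Since $X$ is contractible,
$$\widetilde H_j(X_0;\mathbb Q)=0\qquad(j\le d-2).$$

We now use Brown's criterion [B]. A group acting cocompactly with finite stabilisers on a complex that is $(k-1)$-acyclic over $\mathbb Q$ is of type $FP_k$ over $\mathbb Q$. If the complex is $(k-1)$-connected, the group is of type $F_k$. Thus $\phi_{\mathbb Q}(\Gamma)\ge d-1$, and Theorem B gives equality.

If every $L_{S\setminus T}$ is $(k-1)$-connected, then every pair $(K,K^{S\setminus T})$ is $k$-connected, and hence so is $(X,X_0)$. Then $X_0$ is $(k-1)$-connected and $\Gamma$ is of type $F_k$. ∎

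## 5. Proof of Theorem D

This section is independent of the others. For $r\ge2$, let $x$ generate $\mathbb F_{2^r}^\times$. Put
$$M_r=\mathbb F_{2^r}\rtimes\mathbb Z^2,$$
where $(i,j)$ acts on the additive group by multiplication by $x^i(1+x)^j$.

**Proposition 7.** *There is a single finite 2-complex which, for every $r\ge2$, has a $\mathbb Q$-acyclic regular cover with deck group $M_r$.*

*Proof.* **The complex.** Triangulate the plane, with vertex set $\mathbb Z^2$, by the triangles
$$\Delta_v=[v,v+e_1,v+e_2],\qquad\nabla_v=[v,v+e_1,v+e_1-e_2].$$
For each vertex $v$, attach

- two loops $a_v$ and $y_v$ at $v$;
- a 2-cell $A_v$ along $a_v^2$;
- a 2-cell $B_v$ along the boundary of $\Delta_v$, with the loop $a_w$ inserted at each of its three corners $w$.

Send $a_{(i,j)}$ to $x^i(1+x)^j$ and all other edges to $0$. This is an $\mathbb F_{2^r}$-valued cocycle, since $1+x+(1+x)=0$. It defines a cover on which $M_r$ acts freely. The quotient is our complex modulo translations, which is finite and independent of $r$.

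The rational chain complex of the cover splits as $\bigoplus_\chi C^\chi$, over the additive maps $\chi:\mathbb F_{2^r}\to\mathbb F_2$. Put $\omega(i,j)=\chi(x^i(1+x)^j)$. Then $C^\chi$ is the chain complex with rank one local coefficients, with transport $(-1)^{\omega(v)}$ along $a_v$ and trivial transport along all other edges. The function $\omega$ is doubly periodic, is identically zero only for $\chi=0$, and satisfies
$$\omega(v+e_2)=\omega(v)+\omega(v+e_1). \tag{4}$$

We now alter the attaching maps. Appending a loop $g\,y_v^{\pm1}g^{-1}$ to an attaching map preserves the cocycle. It changes the boundary in $C^\chi$ by $\pm y_v$ times the transport along the path $g$.

Put $\varepsilon=(-1)^{\omega(v)}$ and $\varepsilon'=(-1)^{\omega(v+e_1)}$. Using paths through $a_v$ and $a_{v+e_1}$, we can therefore add
$$(1+\varepsilon)(1+\varepsilon')\,y_v\ \text{ to }\partial B_v,\qquad(1-\varepsilon\varepsilon')\,y_v\ \text{ to }\partial A_{v+e_2},\qquad(1-\varepsilon)(1-\varepsilon')\,y_v\ \text{ to }\partial\nabla_v .$$
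We do this translation-invariantly, and independently of $r$ and $\chi$. For each $v$, exactly one of the three coefficients is non-zero. It remains to compute the homology of the altered $C^\chi$.

**Reduction to the plane.** Let $\Theta$ be the full subgraph of the plane's 1-skeleton on the vertices with $\omega=1$. By (4), each $\Delta_v$ has zero or two vertices in $\Theta$. For a suitable sign, the plane part of the boundary of $B'_v=B_v\pm\Delta_v$ is zero in the first case. In the second case it is $\pm2$ times the edge of $\Theta$ in $\Delta_v$. Every edge of $\Theta$ lies in exactly one $\Delta_v$.

Successively factor out the acyclic subcomplexes spanned by the following pairs:

1. $(a_v,v)$ for $v\in\Theta$;
2. $(A_v,a_v)$ for $v\notin\Theta$;
3. $(A_{v+e_2},y_v)$ for $v+e_2\in\Theta$;
4. $(B'_v,y_v)$ when $\Delta_v$ misses $\Theta$;
5. each remaining $B'_v$, with the edge of $\Theta$ in $\Delta_v$.

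What remains is $C_*(\mathbb R^2,\Theta;\mathbb Q)$ with two changes. There is one extra 1-cycle $y_v$ for each horizontal edge $[v,v+e_1]$ of $\Theta$, and there is an extra term $4y_v$ in the corresponding $\partial\nabla_v$. If $\chi=0$, then $\Theta$ is empty and this complex has the homology of a point.

**The case $\chi\neq0$.** No row of $\omega$ vanishes identically: otherwise all higher rows would vanish by (4), and then all rows by periodicity. So runs of zeros in rows have bounded length.

A *gap of length $l\ge0$* is a horizontal pattern $1\,0^l\,1$. By (4), above a gap of length $l\ge1$ lies a gap of length $l-1$. Below a gap of length $l$ lies either a gap of length $l+1$ or the pattern $0\,1^{l+1}\,0$. In the latter case, a path in $\Theta$ closes the gap from below.

The gaps therefore form finite stacks with lengths $0,1,\dots,l$. Each stack fills a convex polygon whose boundary lies in $\Theta$ and whose interior misses $\Theta$.

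These polygons tile the plane. Indeed, each vertex outside $\Theta$ is interior to one of them. A triangle with all its vertices in $\Theta$ is some $\nabla_v$, and is itself a polygon with $l=0$.

Thus $H_*(\mathbb R^2,\Theta;\mathbb Q)$ is concentrated in degree $2$, with the polygons as a basis. Sending a polygon to its top edge $[v,v+e_1]$ is a bijection onto the horizontal edges of $\Theta$. The connecting map to the span of the extra cycles sends this polygon to $\pm4y_v$, so it is an isomorphism. Hence $C^\chi$ is acyclic. ∎

*Proof of Theorem D.* We apply Leary's branched covering construction [L], with varying covers as in R. Kropholler [K2].

Replace the complex of Proposition 7 by a homotopy equivalent finite flag 2-complex $L$, with $\mathbb Q$-acyclic $M_r$-covers $L_r$. Let $\Sigma$ be the infinite cyclic cover of the Salvetti complex of $L$ given by sending each generator to $1$. It is a 3-dimensional cube complex with a height function, and it has one vertex at each integer height.

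Each vertex link is the flag complex $\widehat L$ obtained by doubling the vertices of $L$. The projection $\widehat L\to L$ is an isomorphism on the ascending link and on the descending link [BB].

Define a complex of groups over $\Sigma$ as follows. At the vertex of height $i$, put the group $M_r$ with $r=|i|+2$. The twisting elements there are given by a cocycle on the link representing $\pi_1\widehat L\to\pi_1L\to M_r$. All other local groups are trivial.

The vertex links of the local developments are covers of $\widehat L$, and so are flag. The complex of groups is therefore non-positively curved, and hence developable [BH, III.$\mathcal C$.4.17]. Its fundamental group $\Phi$ contains every $M_r$. It acts on a CAT(0) cube complex $\widetilde\Sigma$ with quotient $\Sigma$, freely away from the vertices.

Every ascending or descending link in $\widetilde\Sigma$ is some $L_r$, and so is $\mathbb Q$-acyclic. By the Morse lemma of [BB], the inclusion of the level set at height $1/2$ into $\widetilde\Sigma$ is a rational homology equivalence. This level set is thus a $\mathbb Q$-acyclic 2-complex on which $\Phi$ acts freely and cocompactly. Its chain complex is a finite free resolution of $\mathbb Q$ over $\mathbb Q\Phi$ of length $2$. ∎

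## References

- [BL] H. Bass, A. Lubotzky, *Tree Lattices*, Birkhäuser, 2001.
- [BB] M. Bestvina, N. Brady, Morse theory and finiteness properties of groups, *Invent. Math.* 129 (1997).
- [BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.
- [B] K. S. Brown, Finiteness properties of groups, *J. Pure Appl. Algebra* 44 (1987).
- [BKW] K.-U. Bux, R. Köhl, S. Witzel, Higher finiteness properties of reductive arithmetic groups in positive characteristic: the Rank Theorem, *Ann. of Math.* 177 (2013).
- [BW] K.-U. Bux, K. Wortman, Finiteness properties of arithmetic groups over function fields, *Invent. Math.* 167 (2007).
- [D] M. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton, 2008.
- [DDJO] M. Davis, J. Dymara, T. Januszkiewicz, B. Okun, Weighted $L^2$-cohomology of Coxeter groups, *Geom. Topol.* 11 (2007).
- [DJ] J. Dymara, T. Januszkiewicz, Cohomology of buildings and their automorphism groups, *Invent. Math.* 150 (2002).
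- [FHT] B. Farb, G. C. Hruska, A. Thomas, Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices, arXiv:0803.2484.
- [G1] G. Gandini, Finiteness properties of non-uniform lattices on CAT(0) polyhedral complexes, arXiv:1108.0252.
- [G2] G. Gandini, Bounding the homological finiteness length, arXiv:1112.3621.
- [JNW] K. Jankiewicz, S. Norin, D. Wise, Virtually fibering right-angled Coxeter groups, *J. Inst. Math. Jussieu* 20 (2021).
- [K1] P. H. Kropholler, On groups of type $(FP)_\infty$, *J. Pure Appl. Algebra* 90 (1993).
- [K2] R. Kropholler, Constructing groups of type $FP_2$ over fields but not over the integers, arXiv:2102.13509.
- [L] I. Leary, Uncountably many groups of type $FP$, arXiv:1512.06609.
- [LN] I. Leary, B. Nucinkis, Bounding the orders of finite subgroups, *Publ. Mat.* 45 (2001).
- [M] B. Marchionna, Higher properties T and finiteness properties for twin building lattices, arXiv:2611.10101.
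- [R] B. Rémy, Construction de réseaux en théorie de Kac–Moody, *C. R. Acad. Sci. Paris* 329 (1999).
- [Se] J.-P. Serre, *Trees*, Springer, 1980.
- [St] U. Stuhler, Homological properties of certain arithmetic groups in the function field case, *Invent. Math.* 57 (1980).
- [T] A. Thomas, Lattices acting on right-angled buildings, arXiv:math/0508385.
- [TW] A. Thomas, K. Wortman, Infinite generation of non-cocompact lattices on right-angled buildings, arXiv:1009.4235.
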